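\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{enumerate}

\theoremstyle{definition}
\newtheorem{Def}{Definition}[subsection]
\newtheorem{Prop}[Def]{Proposition}
\newtheorem{Lemma}[Def]{Lemma}
\newtheorem{remark}[Def]{Remark}
\newtheorem{Th}{Theorem}

\newcommand{\Q}{\mathbb Q}
\newcommand{\RGC}{\mathsf{RGC}}
\newcommand{\GC}{\mathsf{GC}}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Inv}{Inv}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\sd}{sd}

\begin{document}

\title{On the Merkulov--Willwacher complex and a problem of Morita}
\author{Claude}
\date{Autonomous unpublished manuscript}

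\begin{abstract}
We compute the cohomology of the ribbon graph complex with the full Merkulov--Willwacher differential $\delta+\Delta_1+\Delta_2$. It is one-dimensional in every odd degree and zero in every even degree. We also settle the top weight case of S. Morita's problem on the restriction of rational cohomology classes from $\Out(F_{2g})$ to the mapping class group. In particular, the classes in $H_\bullet(\mathcal M_{g,1})$ given by the Chan--Galatius--Payne construction vanish in the homology of $\Out(F_{2g})$.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

\subsection{Introduction}
This paper treats two questions about ribbon graphs in which the deletion of an edge plays the main role. Denote by $\RGC^k$ the rational vector space spanned by connected ribbon graphs with $k$ edges, the edges being odd. With the vertex splitting differential $\delta$ this is the \textit{Kontsevich--Penner complex}. Up to a known summand, it computes the compactly supported cohomology of the stacks $\mathcal M_{g,n}$, $n\geq 1$, with skew-symmetrised marked points \cite{Pen}, \cite{Kon}.

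S. Merkulov and T. Willwacher \cite{MW} realised $\RGC$ as a deformation complex of a morphism of properads and obtained two further operators. Lie bialgebras give the \textit{Bridgeland differential} $\Delta_1$, which preserves the genus. Involutive Lie bialgebras give an operator $\Delta_2$, which raises the genus by one. Thus there are three differentials:
$$
\delta,\qquad \delta+\Delta_1,\qquad \delta+\Delta_1+\Delta_2.
$$
The cohomology of the second one was the subject of a conjecture of A. C\u{a}ld\u{a}raru (see \cite{AWZ}), proved by A. Kalugin \cite{Kal}: in genus $g\geq 2$ and degree $k$ it is $H^{k-1}_c(\mathcal M_g,\Q)$. The third one defines the DG-Lie algebra
$$
\RGC^{\diamond}:=(\RGC[[\hbar]],\ \delta+\Delta_1+\hbar\Delta_2),
$$
which acts on quantum $A_\infty$-structures by universal deformations \cite{MW}. To our knowledge its cohomology has not been computed, even after inverting $\hbar$.

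\subsection{Main results}
Our first result determines the cohomology of the third differential.\footnote{We include the graph with one vertex and no edges in $\RGC^0$. Leaving it out changes only $H^1$.}

\begin{Th}\label{T1}
For every $k\geq 0$ we have:
$$
H^k(\RGC,\delta+\Delta_1+\Delta_2)\cong
\begin{cases}\Q,& k\text{ odd},\\ 0,& k\text{ even}.\end{cases}
$$
The finitely generated $\Q[[\hbar]]$-module $H^k(\RGC^\diamond)$ has rank one for odd $k$ and is a torsion module for even $k$.
\end{Th}

For ordinary graphs, the differential which splits a vertex or adds an edge was studied by A. Khoroshkin, T. Willwacher and M. \v{Z}ivkovi\'c \cite{KWZ}, who proved that it is essentially acyclic. Theorem \ref{T1} is the ribbon counterpart of their result.

\medskip
The second result concerns the effect of forgetting the ribbon structure. Let $g\geq 2$. Denote by $\Mod_{g,*}$ (resp. $\Mod_g^1$) the mapping class group of a surface of genus $g$ with one marked point (resp. one boundary component). These groups act on a free fundamental group, so we have inclusions:
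$$
\iota\colon \Mod_{g,*}\longrightarrow \Out(F_{2g}),\qquad \iota_1\colon \Mod_g^1\longrightarrow \Aut(F_{2g}).
$$
S. Morita \cite[Problem 18 and Remark 19]{Mor} asks whether $\iota$ and $\iota_1$ are trivial on reduced rational cohomology, and suggests that they are. This holds in degrees $k\leq 8g/5-1$, where the cohomology of both automorphism groups vanishes by the work of A. Hatcher, K. Vogtmann and S. Galatius \cite{HV}, \cite{Gal} (see \cite{GVW} for this range and for computations in low rank).

In high degrees neither side vanishes. The Morita classes in $H_{4g-4}(\Out(F_{2g}),\Q)$ are non-zero by a theorem of A. Kupers, J. Miller and P. Patzt \cite{KMP}. In the same degree the homology of $\Mod_{g,*}$ grows exponentially with $g$, by the work of M. Chan, S. Galatius and S. Payne \cite{CGP}. Their classes come from the top step of the weight filtration $W$. Recall that the weights of $H^\bullet(\Mod_{g,*},\Q)=H^\bullet(\mathcal M_{g,1},\Q)$ are at most $6g-4$. The weights of $H^\bullet(\Mod_g^1,\Q)$, the cohomology of the moduli stack of curves with a non-zero tangent vector, are at most $6g-2$.

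\begin{Th}[S. Morita's problem in top weight]\label{T2}
For every $g\geq 2$ and $k\geq 0$ both of the following morphisms are zero:
\begin{enumerate}[(a)]
\item $\iota^*\colon H^k(\Out(F_{2g}),\Q)\longrightarrow \mathrm{gr}^W_{6g-4}H^k(\Mod_{g,*},\Q)$,
\item $\iota_1^*\colon H^k(\Aut(F_{2g}),\Q)\longrightarrow \mathrm{gr}^W_{6g-2}H^k(\Mod_g^1,\Q)$.
\end{enumerate}
\end{Th}

This does not solve the whole of Morita's problem: the lower weights remain open. Denote by $\GC_2^{(g)}$ the part of loop order $g$ of the Kontsevich graph complex. According to \cite{CGP} we have $H^j(\GC_2^{(g)})\cong W_0H_c^{2g+j}(\mathcal M_g,\Q)$. We pull these classes back to $\mathcal M_{g,1}$ and apply Poincar\'e duality.

\begin{Th}\label{T3}
For every $g\geq 2$ and every $j$ the first of the morphisms
$$
H^j(\GC_2^{(g)})\longrightarrow H_{4g-4-j}(\Mod_{g,*},\Q)\overset{\iota_*}{\longrightarrow} H_{4g-4-j}(\Out(F_{2g}),\Q)
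$$
is injective, and their composition is zero.
\end{Th}

For $j=0$ the source is the weight $g$ part of the Grothendieck--Teichm\"uller Lie algebra \cite{Wil}. So the Morita classes do not arise from this Lie algebra in this way, although the degrees agree.

\subsection{Techniques}
The transpose of $\delta+\Delta_1+\Delta_2$ is the alternating sum over all edges of ``deletion minus contraction''. On possibly disconnected ribbon graphs this operator is a derivation. We identify the resulting commutative DG-algebra with the invariants of a Koszul complex $K$ in P. Deligne's category $\mathrm{Rep}(GL_N)$, where the isolated vertex plays the role of $N$. Over $K$ the symmetry of $V\otimes V$ is homotopic to the identity, $V$ being the standard object. We construct a second, much smaller Koszul complex $B$ with the same property. The invariants of $K\otimes B$ can then be computed in two ways, which reduces Theorem \ref{T1} to a calculation with two generators in each degree at most.

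For Theorem \ref{T2} we write the projection to the top weight, by means of J. Harer's map from arc systems to curve systems, as a sum over ribbon graphs with ordered edges. The position of the two ends of the first edge enters this projection only through the Pfaffian of the intersection form. The Pfaffian is a sum of two terms, each depending on one end. On the other hand, a cochain coming from $\Out(F_{2g})$ sums to zero over the positions of any single half-edge.

\subsection{Relation to cobordism categories}
Filter the complex of Theorem \ref{T1} by the genus. By \cite[Theorem 2]{Kal}, the first page of the spectral sequence consists in genus $g\geq 2$ of the groups $H_c^\bullet(\mathcal M_g,\Q)$. Theorem \ref{T1} says that everything cancels between different genera, except for one class in every second degree. A spectral sequence of this shape was announced by J. Steinebrunner \cite[Corollary 5.25]{St}, in lectures based on joint work with S. Barkan. It comes from the genus filtration of the Madsen--Tillmann spectrum $MTSO(2)$, and we claim no novelty for the existence of such cancellations. What is new is that the Merkulov--Willwacher operator $\Delta_2$ produces them. We do not compare the differentials of the two spectral sequences, and our proofs use neither \cite{St} nor \cite{Kal}.

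\subsection{Structure of the paper}
Section 1 contains the algebraic preliminaries. In Section 2 we describe the Merkulov--Willwacher differential by deletion and contraction. In Section 3 we recall the arc complex and prove three lemmas used for Theorem \ref{T2}. The proofs of the main results are in Section 4.

\section{Preliminaries}

\subsection{Notation}
All (co)homology is taken with coefficients in $\Q$. For a finite set $S$, or a lattice $S$, we write $\det S$ for the top exterior power of the vector space spanned by $S$. The symmetric group is denoted by $\Sigma_n$. All DG-algebras are graded commutative and non-negatively graded, with a differential of degree $-1$. We set $R:=\Q[N,N^{-1}]$.

\subsection{Indecomposables}
For a DG-algebra $A$ with an augmentation $A\to\Q$ and augmentation ideal $\mathfrak m$ we set $\Ind(A):=\mathfrak m/\mathfrak m^2$. We say that $A$ is \textit{quasi-free} if $A=A'[N^{-1}]$, where $A'$ is a DG-algebra which is free as a graded commutative algebra, and $N$ is one of its generators of degree zero.

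\begin{Lemma}\label{AQ}
If two augmented quasi-free DG-algebras are connected by a zigzag of quasi-isomorphisms of augmented DG-algebras, then their complexes $\Ind$ have isomorphic homology.
\end{Lemma}

\begin{proof}
The algebra $A'$ is cofibrant and the cotangent complex commutes with localisation. Hence $\Ind(A)$ computes the Andr\'e--Quillen homology of $A$ with coefficients in $\Q$, which is invariant under quasi-isomorphisms \cite{Qu}.
\end{proof}

\subsection{Deligne's category}
Let $\mathcal D$ be the category $\mathrm{Rep}(GL_N)$ over $R$ \cite[\S 10]{Del2}, with countable direct sums formally adjoined. It is generated by an object $V$ of dimension $N$ and its dual. Morphisms between tensor products of $V$ and $V^*$ form free $R$-modules on wiring diagrams, and a closed wire is evaluated to $N$. Put $\End V:=V\otimes V^*$ and $T_a:=(\End V)^{\otimes a}$. Bending the wires gives an identification:
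\begin{equation}\label{bend}
\Hom(T_a,T_b)\cong \Hom(V^{\otimes(a+b)},V^{\otimes(a+b)})=R[\Sigma_{a+b}].
\end{equation}
An object is called \textit{balanced} if it is a direct sum of direct summands of the objects $T_a$. We use two functors, both commuting with direct sums. The first is the functor of invariants $\Inv:=\Hom(\one,-)$. The second is the symmetric monoidal functor
$$
\Phi\colon\mathcal D\longrightarrow \mathrm{Vect}_\Q,\qquad V\longmapsto\Q,\quad N\longmapsto 1,
$$
which sends every wiring diagram to $1$. The symmetry of $V\otimes V$ is denoted by $P$.

\section{Ribbon graph complexes}

\subsection{Ribbon graphs}
A \textit{ribbon graph} $\Gamma$ consists of a finite set $H(\Gamma)$ of half-edges, a partition of this set into pairs called edges, a permutation $\sigma$ of $H(\Gamma)$ whose cycles are called vertices, and possibly some isolated vertices. We write $E(\Gamma)$ and $V(\Gamma)$ for the sets of edges and vertices. A \textit{corner} is the gap between two consecutive half-edges at a vertex; an isolated vertex has one corner. Thickening $\Gamma$ gives an oriented surface $S(\Gamma)$. Its boundary circles are the \textit{boundaries} of $\Gamma$, and every corner lies on one of them. An \textit{orientation} is an ordering of $E(\Gamma)$ up to even permutations. In all vector spaces below, reversing the orientation changes the sign.

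Let $e=\{h,h'\}$ be an edge. The \textit{deletion} $\Gamma\setminus e$ is obtained by erasing $h$ and $h'$ from the cycles of $\sigma$. A cycle which becomes empty is kept as an isolated vertex. The \textit{contraction} $\Gamma/e$ is obtained by first replacing $\sigma$ with $\sigma\circ(h\,h')$ and then deleting $e$. If $e$ is not a loop, this is the usual contraction. If $e$ is a loop, its vertex is split in two, as in the theory of the Bollob\'as--Riordan polynomial \cite{BR}, \cite{Ch}.

Denote by $\mathsf T$ the span of the isomorphism classes of oriented, possibly disconnected or empty, ribbon graphs. It is graded by the number of edges. Under disjoint union it is the free graded commutative algebra on connected graphs. We write $N$ for the isolated vertex and set:
\begin{equation}\label{dT}
d\Gamma:=\sum_{i=1}^k(-1)^{i-1}\big(\Gamma\setminus e_i-\Gamma/e_i\big).
\end{equation}
Operations on different edges commute, so $\mathsf T$ is a DG-algebra. There are two connected graphs with one edge, the segment $\mathsf s$ and the loop $\mathsf l$, and we have:
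\begin{equation}\label{low}
d\mathsf s=N^2-N=-d\mathsf l.
\end{equation}
Hence $H_0(\mathsf T[N^{-1}])=\Q$, and $\mathsf T[N^{-1}]$ is augmented by $N\mapsto 1$.

\subsection{The Merkulov--Willwacher complex}
We recall the definition from \cite{MW} (see also \cite{CMW}), taking the degree parameter $d$ of \textit{ibid.} equal to zero. To substitute a boundary $b$ of $\Gamma_2$ into a vertex $v$ of $\Gamma_1$ means to remove $v$ and to attach its half-edges to the corners on $b$, summing over all ways which respect the cyclic order. Let $\Gamma_1\circ_j\Gamma_2$ be the sum of all substitutions of $j$ distinct boundaries of $\Gamma_2$ into $j$ distinct vertices of $\Gamma_1$, with the edges of $\Gamma_1$ listed first. The Lie bracket of $\RGC^\diamond$ is the graded commutator of the product
$$
\Gamma_1*\Gamma_2:=\sum_{j\geq 1}\hbar^{j-1}\,\Gamma_1\circ_j\Gamma_2,
$$
and the differential is:\footnote{Other non-zero coefficients of $\mathsf s$ and $\mathsf l$ give isomorphic complexes: one rescales $\hbar$, and rescales each graph according to its numbers of vertices and boundaries.}
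$$
\delta+\Delta_1+\hbar\Delta_2:=[\mathsf m,-],\qquad \mathsf m:=\tfrac12(\mathsf s+\mathsf l).
$$
Here $\delta$ and $\Delta_1$ are the terms with $j=1$ coming from $\mathsf s$ and $\mathsf l$, and $\Delta_2$ collects the terms with $j=2$. The graphs in $\Gamma_1\circ_j\Gamma_2$ have genus $g(\Gamma_1)+g(\Gamma_2)+j-1$.

\begin{Prop}\label{dual}
The complex $(\RGC,\delta+\Delta_1+\Delta_2)$ is dual to $\Ind(\mathsf T[N^{-1}])$.
\end{Prop}

\begin{proof}
The space $\Ind(\mathsf T[N^{-1}])$ is spanned by connected graphs, where the isolated vertex stands for $N-1$. We pair it with $\RGC$ by the signed count of isomorphisms. Let $\Gamma'$ be connected with at least two edges. Each of $\Gamma'\setminus e$ and $\Gamma'/e$ has at most two components. In $\Ind$, a component which is an isolated vertex is erased, and a graph with two components containing edges is zero.

So the transpose of the deletion part of \eqref{dT} sends $\Gamma$ to one half of the sum of all insertions of an ordered pair of new half-edges, into $\Gamma$ or into $\Gamma\sqcup N$, which give a connected graph. The new edge either ends at the new vertex, or has both ends on one boundary of $\Gamma$, or joins two different boundaries. These three kinds of terms give $\frac12\mathsf s\circ_1\Gamma$, $\frac12\mathsf l\circ_1\Gamma$ and $\frac12\mathsf s\circ_2\Gamma$. Their sum is $\mathsf m*\Gamma$ at $\hbar=1$.

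Likewise, the transpose of the contraction part either splits a vertex along a new edge (one side may be empty), or inserts a loop with one empty side into a corner, or merges two vertices into the two sides of a new loop. These terms give $\frac12\Gamma\circ_1\mathsf s$, $\frac12\Gamma\circ_1\mathsf l$ and $\frac12\Gamma\circ_2\mathsf l$, with the new edge moved to the first place. Their sum is $(-1)^{|E(\Gamma)|}\Gamma*\mathsf m$ at $\hbar=1$.

Finally, for the isolated vertex we have $[\mathsf m,N]=\frac12(\mathsf s-\mathsf l)$, which is the transpose of \eqref{low}.
\end{proof}

\section{Arc systems and the top weight}

\subsection{The arc complex}
Fix a closed oriented surface $S$ of genus $g\geq 2$ with a marked point $*$, and write $\Mod:=\Mod_{g,*}$. Let $\mathcal A$ be the simplicial complex of systems of disjoint essential arcs based at $*$. Let $\mathcal A_\infty$ be the subcomplex of systems which do not fill $S$, and let $\mathcal C$ be the complex of curves of $S\setminus *$. We use the following facts from \cite{Har} (see also \cite[\S 2]{Br}).
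\begin{enumerate}[(i)]
\item $\mathcal A$ is contractible, and $\mathcal A\setminus\mathcal A_\infty$ is equivariantly homeomorphic to the Teichm\"uller space, of dimension $6g-4$. Filling systems are dual to ribbon graphs of genus $g$ with one boundary and all valences at least three. Removing an arc corresponds to contracting the dual edge, and the result fills if and only if this edge is not a loop.
\item The order complex $Y$ of the poset of filling systems is contractible. The group $\Mod$ acts on it cocompactly with finite stabilisers.
\item For a non-filling system $\beta$, let $\Upsilon(\beta)$ be the system of essential boundary curves of a regular neighbourhood of $\beta$. The rule $(\beta_0\subset\dots\subset\beta_p)\mapsto\bigcup_i\Upsilon(\beta_i)$ defines an equivariant map $\Psi\colon\sd^2\mathcal A_\infty\to\sd\mathcal C$ of barycentric subdivisions, and $\Psi$ is a homotopy equivalence \cite[Theorem 3.4]{Har}.
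\end{enumerate}
The complex $Y$ is the union of the dual cells $D(\beta)$ of the filling systems. Consider the composition:
$$
\theta\colon C_c^k(Y)\longrightarrow C_{6g-4-k}(\mathcal A,\mathcal A_\infty)\overset{\partial}{\longrightarrow}\widetilde C_{6g-5-k}(\mathcal A_\infty)\overset{\Psi\circ\sd^2}{\longrightarrow}\widetilde C_{6g-5-k}(\sd\mathcal C).
$$
The first arrow is $a\mapsto\sum_\beta a(D(\beta))\beta$, and the second retains the non-filling faces in the boundary. All three arrows are equivariant quasi-isomorphisms. The norm map identifies the coinvariants of $C_c^\bullet(Y)$ with the invariant cochains on $Y$. Hence we get a morphism:
$$
\bar\theta\colon H^k(\Mod)\longrightarrow\widetilde H_{6g-5-k}(\mathcal C/\Mod).
$$

\begin{Lemma}\label{top}
The kernel of $\bar\theta$ is $W_{6g-5}H^k(\Mod)$.
\end{Lemma}

\begin{proof}
W. Harvey's bordification of the Teichm\"uller space is a contractible cocompact $\Mod$-manifold with corners, and $\mathcal C$ is the nerve of the cover of its boundary by faces, which are contractible \cite{Hv}. Poincar\'e--Lefschetz duality and the boundary map give a second equivariant quasi-isomorphism $\theta'$, with the same source and target as $\theta$. The space $\mathcal C/\Mod$ is the dual complex of the boundary of $\overline{\mathcal M}_{g,1}$. On coinvariants $\theta'$ induces the standard projection of $H^k(\mathcal M_{g,1})$ onto its top weight quotient (\cite{Del1}; see \cite{CGP} for stacks).

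It remains to see that $\theta$ is homotopic to a non-zero multiple of $\theta'$. The complex $C_\bullet(Y)$ is a finite resolution of $\Q$ by finitely generated projective $\Q[\Mod]$-modules, and $C_c^\bullet(Y)$ is its dual. Composition with $\theta'$ identifies the homotopy classes of equivariant chain maps $C_c^\bullet(Y)\to\widetilde C_{6g-5-\bullet}(\sd\mathcal C)$ with the homotopy classes of endomorphisms of $C_c^\bullet(Y)$. By duality the latter form the space $\Hom_{\Mod}(\Q,\Q)=\Q$. The multiple is non-zero because $\theta$ is a quasi-isomorphism.
\end{proof}

\subsection{Orientations and Pfaffians}
In the rest of this section $G$ is a connected graph of rank $2g$ with all valences at least three. A ribbon structure $\rho$ on $G$ defines an intersection form $\omega_\rho$ on $H_1(G,\mathbb Z)$. For a basis $x_1,\dots,x_{2g}$ of this lattice we set:
$$
\Pf(\rho):=\Pf\big(\omega_\rho(x_i,x_j)\big)\,x_1\wedge\dots\wedge x_{2g}\in\det H_1(G).
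$$
This does not depend on the basis. It is a generator of the integral determinant if $\rho$ has one boundary. Otherwise it is zero, since the boundaries give non-zero elements of the radical.

\begin{Lemma}\label{pf}
Let $e=\{h,h'\}$ be an edge of $G$, and let $\rho_0$ be a ribbon structure on $G\setminus e$ with exactly two boundaries. There are functions $p,p'$ on the set of corners of $\rho_0$, with values in $\det H_1(G)$, such that
$$
\Pf(\rho)=p(c)+p'(c')
$$
whenever $\rho$ is obtained from $\rho_0$ by inserting $h$ into the corner $c$ and $h'$ into the corner $c'$.
\end{Lemma}

\begin{proof}
If $G\setminus e$ is disconnected, then $H_1(G)=H_1(G\setminus e)$ and $\omega_\rho=\omega_{\rho_0}$, so $\Pf(\rho)$ is constant.

Suppose that $G\setminus e$ is connected, and let $b$ be one of its two boundaries. Choose a basis $b,x_1,\dots,x_{2g-2}$ of $H_1(G\setminus e,\mathbb Z)$, and complete it to a basis of $H_1(G,\mathbb Z)$ by a cycle $\gamma$ which runs through $e$ once. The restriction of $\omega_\rho$ to $H_1(G\setminus e)$ is $\omega_{\rho_0}$, and $b$ lies in its radical. Expanding the Pfaffian along the row of $b$, we see that $\Pf(\rho)$ is $\omega_\rho(b,\gamma)$ times an element independent of $\rho$.

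The cycle $\gamma$ consists of the core of the band $e$ and a path in $S(G\setminus e,\rho_0)$ joining $c$ and $c'$. Such a path meets a curve parallel to $b$ with intersection number $\pm(\chi(c)-\chi(c'))$, where $\chi$ is the characteristic function of the set of corners on $b$ and the sign is fixed. The result follows.
\end{proof}

We recall the orientation conventions of \cite{Kon} and \cite{CoV}. Put $\mathrm{or}(G):=\det E(G)\otimes\det H_1(G)$. The cellular chain complex of $G$ gives an isomorphism:
$$
\mathrm{or}(G)\cong\det V(G)\otimes\det H(G).
$$
In these terms, the contraction of an edge $\{f,f'\}$ with $f$ at $v$ and $f'$ at $v'$ sends $(v\wedge v'\wedge\xi)\otimes(f\wedge f'\wedge\zeta)$ to $(v\wedge\xi)\otimes\zeta$, up to a sign depending only on the numbers of edges and vertices.

A trivalent ribbon graph $\Gamma$ has a distinguished generator $\kappa(\Gamma)\in\mathrm{or}(\Gamma)$: order the vertices, and list the half-edges vertex by vertex in their cyclic order. It does not depend on the choices, and it changes sign when the cyclic order at one vertex is reversed. The two resolutions of a four-valent vertex $(h_1h_2h_3h_4)$ induce the orientations $h_1\wedge h_2\wedge h_3\wedge h_4$ and $h_2\wedge h_3\wedge h_4\wedge h_1$, which are opposite. Since contraction preserves $\Pf$, the elements $o(\Gamma)\in\det E(\Gamma)$ defined by
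\begin{equation}\label{ori}
o(\Gamma)\otimes\Pf(\Gamma)=\kappa(\Gamma)
\end{equation}
orient the top simplices of $\mathcal A\setminus\mathcal A_\infty$ coherently. We use this orientation to define the dual cells.

\subsection{Cochains from Outer space}
Let $X$ be the spine of Outer space of rank $2g$, with separating edges allowed. It is contractible and $\Out(F_{2g})$ acts on it with finite stabilisers \cite{CuV}. Forgetting the ribbon structure gives an $\iota$-equivariant simplicial map $Y\to X$, which induces $\iota^*$ on invariant cochains.

Fix an invariant $k$-cochain $a$ on $X$. A marked graph $\widehat G$ with an ordered forest $f_1,\dots,f_k$ defines the simplex $[\widehat G,\widehat G/f_1,\dots,\widehat G/\{f_1,\dots,f_k\}]$ of $X$. The value of $a$ on it does not depend on the marking, and we denote it by $a(\widehat G;f_1,\dots,f_k)$.

Suppose that $G$ has $6g-3-k$ edges. An \textit{expansion} of a ribbon graph $(G,\rho)$ is a trivalent ribbon graph $\widehat\Gamma$, obtained by replacing each vertex with a planar trivalent tree compatible with its cyclic order, together with an ordering $f_1,\dots,f_k$ of the new edges. For $\lambda\in\mathrm{or}(G)$ and for $\rho$ with any number of boundaries we set:
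$$
L(\rho,\lambda):=\sum_{\text{expansions}}\frac{f_1\wedge\dots\wedge f_k\wedge\lambda}{\kappa(\widehat\Gamma)}\;a(\widehat\Gamma;f_1,\dots,f_k).
$$
This is linear in $\lambda$. If $\rho$ has one boundary, the expansions are the top simplices of the dual cell. So for an orientation $o\in\det E(G)$ we get from \eqref{ori}:
\begin{equation}\label{cell}
a\big(D(G,\rho,o)\big)=\pm L\big(\rho,o\otimes\Pf(\rho)\big),
\end{equation}
with a sign depending only on $g$ and $k$.

\begin{Lemma}\label{shuffle}
Let $h$ be a half-edge of $G$. Fix at every vertex a cyclic order of the half-edges different from $h$. Then $\sum_\rho L(\rho,\lambda)=0$, where $\rho$ runs over all insertions of $h$ into the cyclic order at its vertex.
\end{Lemma}

\begin{proof}
In an expansion $\widehat\Gamma$, reverse the cyclic order at the trivalent vertex containing $h$. This moves $h$ to the other side of the tree and does not change the cyclic order of the remaining leaves. So it is an involution on the set of all terms of the sum. It preserves $a(\widehat\Gamma;f_1,\dots,f_k)$ and changes the sign of $\kappa(\widehat\Gamma)$.
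\end{proof}

\begin{remark}
In M. Kontsevich's description \cite{Kon}, $\iota^*$ comes from the inclusion of Lie words into associative words. Lemma \ref{shuffle} is the classical fact that Lie words are orthogonal to shuffles with one letter.
\end{remark}

\section{Proofs of the main results}

\subsection{A comparison lemma}

\begin{Def}
We say that a DG-algebra $A$ in $\mathcal D$ \textit{trivialises the symmetry} if $(1-P)\otimes 1_A$ is a boundary in the complex $\Hom(V\otimes V,V\otimes V\otimes A)$.
\end{Def}

\begin{Lemma}\label{key}
Suppose that $A$ trivialises the symmetry. Let $C\to C'$ be a morphism of non-negatively graded complexes of balanced objects such that $\Phi(C)\to\Phi(C')$ is a quasi-isomorphism. Then $\Inv(C\otimes A)\to\Inv(C'\otimes A)$ is a quasi-isomorphism.
\end{Lemma}

\begin{proof}
Let $I$ be the class of morphisms $f\colon Z\to Z'$ of $\mathrm{Rep}(GL_N)$ such that $f\otimes 1_A$ is a boundary in $\Hom(Z,Z'\otimes A)$. It is closed under $R$-linear combinations, and under composition and tensor product with arbitrary morphisms. In particular it is closed under traces and under bending of wires.

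By assumption $1-P\in I$, so $1-w\in I$ for every permutation $w$ of the factors of a tensor power of $V$. Moreover $\tr(1-P)=N^2-N$ lies in $I$, and hence so does $N-1$. By \eqref{bend}, the class $I$ contains every morphism $T_a\to T_b$ which is killed by $\Phi$.

Put $F(Z):=H_\bullet(\Inv(Z\otimes A))$. If $f\in I$, then a primitive of $f\otimes 1_A$ extends $A$-linearly to a null-homotopy of $f\otimes\mathrm{id}_A$, so $F(f)=0$. For balanced $Z$ every vector $v\in\Phi(Z)$ lifts to a morphism $\tilde v\colon\one\to Z$. Therefore the rule $v\otimes\alpha\mapsto F(\tilde v)\alpha$ is well defined, and gives a natural transformation:
$$
\Phi(Z)\otimes F(\one)\longrightarrow F(Z).
$$
It is an isomorphism for $Z=T_a$, because any two wiring diagrams $\one\to T_a$ and $T_a\to\one$ are inverse to each other modulo $I$. By additivity it is an isomorphism for all balanced $Z$.

Now filter the first quadrant double complex $\Inv(C\otimes A)$ by the degree in $C$. The second page of the spectral sequence is $H_\bullet(\Phi(C))\otimes F(\one)$, naturally in $C$. This proves the lemma.
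\end{proof}

\subsection{Two Koszul complexes}
Put $U:=\Sym^2(\End V)$ and consider the morphism:
$$
\varphi\colon U\longrightarrow\one,\qquad \varphi(y\cdot z):=\tr(y)\tr(z)-\tr(yz)=\tr\big((1-P)(y\otimes z)\big).
$$
Let $K:=\Lambda^\bullet U$ be the Koszul complex of $\varphi$, with $U$ placed in degree one.

\begin{Prop}\label{K}
We have the following:
\begin{enumerate}[(i)]
\item $\Inv(K)\cong\mathsf T[N^{-1}]$ as DG-algebras.
\item $K$ trivialises the symmetry.
\item Let $\Lambda[x]$ be the exterior algebra on a cycle $x$ of degree one. The morphism $\Lambda[x]\otimes\one\to K$, $x\mapsto\mathsf s+\mathsf l$, becomes an isomorphism after applying $\Phi$.
\end{enumerate}
\end{Prop}

\begin{proof}
(i) The $R$-module $\Inv(T_{2k})$ has a basis indexed by the permutations $\sigma$ of the $2k$ tensor factors, and a permutation of the factors acts by conjugation. We regard the factors as half-edges, grouped into $k$ pairs. Passing to $\Lambda^kU$, we obtain the $R$-span of the isomorphism classes of oriented ribbon graphs with $k$ edges and no isolated vertices. Applying $\tr$ to a factor erases the corresponding half-edge from its cycle, and produces a factor $N$ if the cycle becomes empty. Applying $P$ to two factors multiplies $\sigma$ by their transposition. Hence the Koszul differential is \eqref{dT}.

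(ii) The object $T_2=\End(V\otimes V)$ is self-dual under the trace pairing. Take the coevaluation $\one\to T_2\otimes T_2$ and project the second factor to $U=K_1$. The differential of this element is the element of $\Inv(T_2)$ which represents $\varphi$, that is, $1-P$.

(iii) The element $\mathsf s+\mathsf l$ is a cycle by \eqref{low}. We have $\Phi(U)=\Q$, $\Phi(\varphi)=0$ and $\Phi(\mathsf s+\mathsf l)=2$.
\end{proof}

Next consider the free graded commutative algebra in $\mathcal D$ on the coordinates of a vector $u$ and a covector $u^*$, both of degree zero, and of a matrix $\eta$ of degree one. In other words, its generators are $V^*\oplus V$ in degree zero and $(\End V)^*$ in degree one, and $u,u^*,\eta$ are the tautological invariant tensors. We give it the differential:
$$
du=du^*=0,\qquad d\eta=1-uu^*.
$$
Let $B$ be the DG-subalgebra on which the degrees in $u$ and $u^*$ are equal. Its terms are balanced.

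\begin{Prop}\label{B}
We have the following:
\begin{enumerate}[(i)]
\item $B$ trivialises the symmetry.
\item The unit $\Q\to\Phi(B)$ is a quasi-isomorphism.
\item The DG-algebra $\Inv(B)$ is quasi-free and $H_0(\Inv(B))=\Q$. The homology of $\Ind(\Inv(B))$ is one-dimensional in the degrees $3,5,7,\dots$ and zero in all other degrees.
\end{enumerate}
\end{Prop}

\begin{proof}
(i) Put $q:=uu^*$. The coordinates of $u$ commute, so $(1-P)(q\otimes q)=0$. Hence:
$$
d\big((1-P)(\eta\otimes 1+q\otimes\eta)\big)=(1-P)(1-q\otimes q)=1-P.
$$

(ii) We have $\Phi(B)=\Q[q]\otimes\Lambda[\eta]$ with $d\eta=1-q$.

(iii) A wiring diagram in $\Inv(B)$ is a disjoint union of intervals and circles which carry copies of $\eta$. A circle with an even positive number of copies is zero, as it has an odd symmetry. So $\Inv(B)$ is the free graded commutative $R$-algebra on the following elements of degree $j$:
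$$
s_j:=u^*\eta^ju\quad(j\geq 0),\qquad t_j:=\tr(\eta^j)\quad(j\text{ odd}).
$$
Put $t_0:=N$, and $t_j:=0$ for even $j>0$. The Leibniz rule and the cyclicity of the trace give:
$$
ds_j=\sum_{a+b=j-1}(-1)^a(s_{j-1}-s_as_b),\qquad dt_j=j\,(t_{j-1}-s_{j-1})\quad(j\text{ odd}).
$$
In particular $dt_1=N-s_0$ and $ds_1=s_0-s_0^2$. Since $N$ is invertible, $H_0=\Q$, and the augmentation sends both $N$ and $s_0$ to $1$.

Let $\nu$ and $\tau$ be the classes of $N-1$ and $s_0-1$ in $\Ind(\Inv(B))$. In this complex we have:
$$
dt_1=\nu-\tau,\qquad ds_1=-\tau,
$$
$$
dt_j=-j\,s_{j-1},\qquad ds_j=-s_{j-1},\qquad ds_{j-1}=0\qquad(j\geq 3\text{ odd}).
$$
Hence the elements $t_j-js_j$, for odd $j\geq 3$, form a basis of the homology.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Consider the morphisms of DG-algebras:
$$
\mathsf T[N^{-1}]\cong\Inv(K)\longrightarrow\Inv(K\otimes B)\longleftarrow\Lambda[x]\otimes\Inv(B).
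$$
The left arrow is a quasi-isomorphism by Lemma \ref{key}, applied to $A=K$ and the morphism $\one\to B$. The right arrow is a quasi-isomorphism by the same lemma, applied to $A=B$ and the morphism $\Lambda[x]\otimes\one\to K$. The hypotheses were checked in Propositions \ref{K} and \ref{B}. All three algebras are augmented by the projection to $H_0=\Q$, and the outer two are quasi-free. By Lemma \ref{AQ} we get:
$$
H_\bullet\big(\Ind(\mathsf T[N^{-1}])\big)\cong\Q x\oplus H_\bullet\big(\Ind(\Inv(B))\big).
$$
The right-hand side is one-dimensional in each odd degree and zero in each even degree. The first claim now follows from Proposition \ref{dual}.

After inverting $\hbar$, the map $\Gamma\mapsto\hbar^{g(\Gamma)}\Gamma$ is an isomorphism which intertwines $\delta+\Delta_1+\Delta_2$ with $\delta+\Delta_1+\hbar\Delta_2$. Since each $\RGC^k$ is finite-dimensional, the second claim follows.
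\end{proof}

\subsection{S. Morita's problem in top weight}

\begin{proof}[Proof of Theorem \ref{T2}]
(a) Let $a$ be an invariant $k$-cocycle on $X$, restricted to $Y$. By Lemma \ref{top} it is enough to show that $\theta(a)=0$ in the coinvariants $\widetilde C_\bullet(\sd\mathcal C)_{\Mod}$. Put $m:=6g-4-k$.

Let $\Gamma=(G,\rho)$ be dual to a filling system, and let $\mathbf e=(e_0,\dots,e_m)$ be an ordering of its edges. Denote by $\beta_i$ the system of arcs dual to $e_0,\dots,e_i$. If $e_m$ is a loop, let $Z(\rho,\mathbf e)$ be the class in the coinvariants of the chain $\Psi(\sd[\beta_0\subset\dots\subset\beta_{m-1}])$. Otherwise put $Z(\rho,\mathbf e):=0$.

The first arrow in the definition of $\theta$ sends $a$ to $\sum_\Gamma a(D(\Gamma))\,\Gamma/|\Aut\Gamma|$, the sum being over isomorphism classes of ribbon graphs. We group the terms according to the underlying graph $G$ and use \eqref{cell}. Up to an overall sign we obtain:
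\begin{equation}\label{sum}
\theta(a)=\sum_G\frac1{|\Aut G|}\sum_{\mathbf e}\sum_\rho L\big(\rho,(e_0\wedge\dots\wedge e_m)\otimes\Pf(\rho)\big)\,Z(\rho,\mathbf e),
\end{equation}
where $\rho$ runs over the ribbon structures on $G$ with one boundary.

We claim that $Z(\rho,\mathbf e)$ depends on $\rho$ only through its restriction $\rho_0$ to $G\setminus e_0$. The complement in $S$ of a regular neighbourhood of $\beta_i$ is the thickening of $\Gamma\setminus\{e_0,\dots,e_i\}$, and $\Upsilon(\beta_i)$ consists of the boundary curves of those of its components which are not discs. All these curves lie in the surface $S_0:=S(G\setminus e_0,\rho_0)$, where they are determined by $\rho_0$ and $\mathbf e$. The complement of $S_0$ in $S$ is a neighbourhood of a single arc, hence an annulus containing $*$. In particular $\rho_0$ has exactly two boundaries. Any two orientation-preserving embeddings of $S_0$ into $S$ with such a complement differ by an element of $\Mod$. This proves the claim.

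Now fix $G$, $\mathbf e$ and a ribbon structure $\rho_0$ on $G\setminus e_0$ with two boundaries. Write $e_0=\{h,h'\}$ and $o:=e_0\wedge\dots\wedge e_m$. By the claim, the corresponding part of \eqref{sum} is a multiple of the number
$$
\sum_\rho L\big(\rho,o\otimes\Pf(\rho)\big).
$$
Here we may sum over all extensions $\rho$ of $\rho_0$, since $\Pf(\rho)=0$ when $\rho$ has more than one boundary. By Lemma \ref{pf} this number equals:
$$
\sum_\rho L\big(\rho,o\otimes p(c)\big)+\sum_\rho L\big(\rho,o\otimes p'(c')\big).
$$
In the first sum, insert $h$ first. This fixes $c$, and the remaining sum over the insertions of $h'$ is zero by Lemma \ref{shuffle}. The second sum vanishes in the same way, with $h$ and $h'$ interchanged. Hence $\theta(a)=0$.

(b) This part is formal. The inclusions $\iota_1$ and $\iota$ give a morphism from the extension $\mathbb Z\to\Mod_g^1\to\Mod_{g,*}$ to the extension $F_{2g}\to\Aut(F_{2g})\to\Out(F_{2g})$. The generator of $\mathbb Z$ goes to the boundary word or its inverse, which is a product of commutators. So $H^1(F_{2g})\to H^1(\mathbb Z)$ is zero. Both Hochschild--Serre spectral sequences have two rows. By their naturality, the image of $\iota_1^*$ is killed by the fibre integration $H^k(\Mod_g^1)\to H^{k-1}(\Mod_{g,*})$. By the Gysin sequence this image consists of classes pulled back from $\mathcal M_{g,1}$, and these have weights at most $6g-4$.
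\end{proof}

\begin{remark}
For odd $g$, part (a) also follows from a symmetry argument. An orientation-reversing mapping class fixes the image of $\iota^*$ and acts on the top weight quotient by $(-1)^{3g-2}$. For even $g$ this argument gives nothing.
\end{remark}

\begin{proof}[Proof of Theorem \ref{T3}]
The forgetful morphism $\pi\colon\mathcal M_{g,1}\to\mathcal M_g$ is proper. Its pullback on compactly supported cohomology preserves $W_0$. It is injective, because $\pi_*(\psi\cdot\pi^*y)=(2g-2)y$, where $\psi$ is the class of the cotangent line. Under Poincar\'e duality, $W_0H_c^{2g+j}(\mathcal M_{g,1})$ becomes the subspace of $H_{4g-4-j}(\Mod_{g,*})$ which annihilates $W_{6g-5}H^{4g-4-j}(\Mod_{g,*})$. By Theorem \ref{T2} this subspace annihilates the image of $\iota^*$. Hence it lies in the kernel of $\iota_*$.
\end{proof}

\begin{thebibliography}{CMW}

\bibitem[AW\v{Z}]{AWZ} A. Andersson, T. Willwacher and M. \v{Z}ivkovi\'c, \emph{Oriented hairy graphs and moduli spaces of curves}, arXiv:2005.00439.

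\bibitem[BR]{BR} B. Bollob\'as and O. Riordan, \emph{A polynomial of graphs on surfaces}, Math. Ann. \textbf{323} (2002).

\bibitem[Br]{Br} N. Broaddus, \emph{Homology of the curve complex and the Steinberg module of the mapping class group}, Duke Math. J. \textbf{161} (2012).

\bibitem[CMW]{CMW} R. Campos, S. Merkulov and T. Willwacher, \emph{The Frobenius properad is Koszul}, Duke Math. J. \textbf{165} (2016).

\bibitem[CGP]{CGP} M. Chan, S. Galatius and S. Payne, \emph{Tropical curves, graph complexes, and top weight cohomology of $\mathcal M_g$}, J. Amer. Math. Soc. \textbf{34} (2021).

\bibitem[Ch]{Ch} S. Chmutov, \emph{Generalized duality for graphs on surfaces and the signed Bollob\'as--Riordan polynomial}, J. Combin. Theory Ser. B \textbf{99} (2009).

\bibitem[CoV]{CoV} J. Conant and K. Vogtmann, \emph{On a theorem of Kontsevich}, Algebr. Geom. Topol. \textbf{3} (2003).

\bibitem[CuV]{CuV} M. Culler and K. Vogtmann, \emph{Moduli of graphs and automorphisms of free groups}, Invent. Math. \textbf{84} (1986).

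\bibitem[De1]{Del1} P. Deligne, \emph{Th\'eorie de Hodge II}, Publ. Math. IH\'ES \textbf{40} (1971).

\bibitem[De2]{Del2} P. Deligne, \emph{La cat\'egorie des repr\'esentations du groupe sym\'etrique $S_t$, lorsque $t$ n'est pas un entier naturel}, Algebraic groups and homogeneous spaces, Tata Inst. Fund. Res., 2007.

\bibitem[Ga]{Gal} S. Galatius, \emph{Stable homology of automorphism groups of free groups}, Ann. of Math. \textbf{173} (2011).

\bibitem[GVW]{GVW} M. Grego, T. V\'itek and T. Willwacher, \emph{The homology of $\Out(F_8)$ and $\Aut(F_7)$}, arXiv:2609.30872.

\bibitem[Har]{Har} J. Harer, \emph{The virtual cohomological dimension of the mapping class group of an orientable surface}, Invent. Math. \textbf{84} (1986).

\bibitem[Hv]{Hv} W. Harvey, \emph{Boundary structure of the modular group}, Riemann surfaces and related topics, Ann. of Math. Stud. \textbf{97}, 1981.

\bibitem[HV]{HV} A. Hatcher and K. Vogtmann, \emph{Cerf theory for graphs}, J. London Math. Soc. \textbf{58} (1998).

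\bibitem[Ka]{Kal} A. Kalugin, \emph{On the Caldararu and Willwacher conjectures}, arXiv preprint, 2022.

\bibitem[KW\v{Z}]{KWZ} A. Khoroshkin, T. Willwacher and M. \v{Z}ivkovi\'c, \emph{Differentials on graph complexes}, Adv. Math. \textbf{307} (2017).

\bibitem[Ko]{Kon} M. Kontsevich, \emph{Formal (non)commutative symplectic geometry}, The Gelfand Mathematical Seminars 1990--1992, Birkh\"auser, 1993.

\bibitem[KMP]{KMP} A. Kupers, J. Miller and P. Patzt, preprint on the non-triviality of the Morita classes, as cited in \cite{GVW}.

\bibitem[MW]{MW} S. Merkulov and T. Willwacher, \emph{Props of ribbon graphs, involutive Lie bialgebras and moduli spaces of curves}, arXiv:1511.07808.

\bibitem[Mo]{Mor} S. Morita, \emph{Cohomological structure of the mapping class group and beyond}, Proc. Sympos. Pure Math. \textbf{74} (2006); numbering as in arXiv:math/0507308.

\bibitem[Pe]{Pen} R. Penner, \emph{Perturbative series and the moduli space of Riemann surfaces}, J. Differential Geom. \textbf{27} (1988).

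\bibitem[Qu]{Qu} D. Quillen, \emph{On the (co-)homology of commutative rings}, Proc. Sympos. Pure Math. \textbf{17} (1970).

\bibitem[St]{St} J. Steinebrunner, \emph{2-dimensional TFTs via modular $\infty$-operads}, arXiv:2506.22104.

\bibitem[Wi]{Wil} T. Willwacher, \emph{M. Kontsevich's graph complex and the Grothendieck--Teichm\"uller Lie algebra}, Invent. Math. \textbf{200} (2015).

\end{thebibliography}

\end{document}
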